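\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[A converse to Kerzman's theorem]{A Converse to Kerzman's Theorem and Hypoellipticity of the $\db$-Neumann Problem on Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kerzman deduced from local regularity for $\db$ that the Bergman kernel is smooth up to the boundary away from the diagonal. We prove the converse, with no assumption on the type. On a smooth piece of the boundary of a bounded pseudoconvex domain, off-diagonal smoothness of the Bergman kernel is equivalent to pseudolocality of the Bergman projection, to hypoellipticity of the canonical solution of $\db$, and to localization of the kernel modulo smooth functions. In $\CC^2$ it is also equivalent to hypoellipticity of the $\db$-Neumann problem. These conditions depend only on the germ of the boundary, they pass to unbounded domains, and they force Catlin's Property~(P). In particular, on smoothly bounded pseudoconvex domains, hypoellipticity of the $\db$-Neumann operator implies compactness, and off-diagonal smoothness of the Bergman kernel implies Condition~R.
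\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\CC^n$, $n\ge2$, be a pseudoconvex domain. We write $A^2(\Omega)$ for its Bergman space, $P_\Omega$ for the Bergman projection and $K_\Omega(z,w)$ for the Bergman kernel. If $\Omega$ is bounded, $N_q$ denotes the $\db$-Neumann operator on $(0,q)$-forms for the Euclidean metric. In 1972, Kerzman \cite{Ke72} proved that the Bergman kernel of a smoothly bounded strongly pseudoconvex domain is smooth on $\ov\Omega\times\ov\Omega$ outside the boundary diagonal. Bell \cite{Be86} and Boas \cite{Bo87} extended this to boundary points of finite type, where Catlin's subelliptic estimates \cite{Ca87} are available. S.-C.~Chen \cite{Ch96} showed that it fails on convex domains with an analytic disc in the boundary.

These positive results derive the smoothness of the kernel from local regularity of the $\db$-Neumann problem. This raises the following problem.

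\begin{problem}
Does smoothness of the Bergman kernel off the boundary diagonal imply, conversely, local regularity for $\db$? What do these conditions force on the boundary?
\end{problem}

To our knowledge, no converse was known. The difficulty is that the hypothesis says nothing at the diagonal, where Sobolev estimates for $P_\Omega$ are decided, and such estimates can fail on smoothly bounded pseudoconvex domains \cite{Chr96}. The kernel criteria for Condition~R of Bell and Boas \cite{BB81} require bounds that hold all the way to the diagonal.

We work locally. Call $(\Omega,U)$ \emph{admissible} if $\Omega\subset\CC^n$ is a pseudoconvex domain, $U\subset\CC^n$ is open, $\p\Omega\cap U$ is a smooth hypersurface with $\Omega$ on one side, and the following holds at each $p\in\p\Omega\cap U$:
\begin{itemize}
\item[(B)] there is a bounded plurisubharmonic function $\varphi$ on $\Omega$ such that $\varphi-|z|^2$ is plurisubharmonic near $p$.
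\end{itemize}
Condition (B) is automatic when $\Omega$ is bounded. Nothing is assumed about the regularity of $\p\Omega\sm U$. Smoothness on a set $V\cap\ov\Omega$ always means $C^\infty$ smoothness up to the boundary. Our first main result answers the first question.

\begin{theorem}\label{thm:main}
Let $(\Omega,U)$ be admissible. The following are equivalent.
\begin{itemize}
\item[(i)] $K_\Omega$ is smooth on $(U\cap\ov\Omega)\times(U\cap\ov\Omega)\sm\{(x,x):x\in\p\Omega\}$.
\item[(ii)] If $V\subset U$ is open and $f\in L^2(\Omega)$ is smooth on $V\cap\ov\Omega$, then $P_\Omega f$ is smooth on $V\cap\ov\Omega$.
\item[(iii)] If $V\subset U$ is open, $u\in L^2(\Omega)$ is orthogonal to $A^2(\Omega)$, and $\db u\in L^2_{(0,1)}(\Omega)$ is smooth on $V\cap\ov\Omega$, then $u$ is smooth on $V\cap\ov\Omega$.
\item[(iv)] If $p\in\p\Omega\cap U$ and $G$ is a bounded pseudoconvex domain that coincides with $\Omega$ near $p$, then $K_G-K_\Omega$ is smooth near $(p,p)$ in $\ov\Omega\times\ov\Omega$.
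\end{itemize}
If $n=2$ and $\Omega$ is bounded, they are also equivalent to:
\begin{itemize}
\item[(v)] If $V\subset U$ is open and $\alpha\in L^2_{(0,1)}(\Omega)$ is smooth on $V\cap\ov\Omega$, then $N_1\alpha$ is smooth on $V\cap\ov\Omega$.
\end{itemize}
\end{theorem}

On bounded domains, (v) implies (iii) in every dimension, because $u=\db^*N_1\db u$. We do not prove the reverse implication for $n\ge3$. Some hypothesis such as (B) is needed: the product of $\CC^{n-1}$ and a disc has trivial Bergman space, so it satisfies (i) and (ii) but not (iv).

Sufficient conditions for hypoellipticity reach beyond finite type, notably through Kohn's superlogarithmic estimates \cite{Ko02}. In the other direction, Catlin \cite{Ca81} and Diederich--Pflug \cite{DP81} showed that analytic discs in the boundary obstruct hypoellipticity of $\db$. Our second main result gives a stronger necessary condition for the canonical solution. A compact set $X\subset\CC^n$ has \emph{Property (P)} if, for every $M>0$, there is a smooth function $0\le\lambda\le1$ near $X$ whose complex Hessian is at least $M$ on $X$ \cite{Ca84,Si87}. This excludes analytic discs in $X$, and Sibony \cite{Si87} found smooth pseudoconvex boundaries without discs on which it fails.

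\begin{theorem}\label{thm:P}
Let $(\Omega,U)$ be admissible and satisfy \textup{(i)}. Then every compact subset of $\p\Omega\cap U$ has Property \textup{(P)}.
\end{theorem}

\begin{corollary}\label{cor:compact}
Let $\Omega\subset\CC^n$ be a smoothly bounded pseudoconvex domain. Suppose that $N_1$ is hypoelliptic, or only that $K_\Omega$ is smooth on $\ov\Omega\times\ov\Omega$ off the boundary diagonal. Then $N_q$ is compact for $1\le q\le n$, and $N_q$ and $P_\Omega$ are bounded on every Sobolev space $W^s(\Omega)$, $s\ge0$. In particular, $\Omega$ satisfies Condition~R.
\end{corollary}

We refer to \cite{FS01,St10} for compactness and its relation to the other regularity properties. No converse of Theorem~\ref{thm:P} should be expected: by Christ \cite{Chr02}, the Kohn Laplacian of a tube can fail to be hypoelliptic even when the weakly pseudoconvex points form a totally real set.

Localization as in (iv) was proved at points of finite type by Engli\v s \cite{En01} for bounded domains, and by Hsiao--Huang--Li \cite{HHL26} for unbounded ones. Theorem~\ref{thm:main} determines exactly when it holds. Our third main result shows that the answer depends only on the boundary germ.

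\begin{theorem}\label{thm:local}
Let $(\Omega,U)$ be admissible and satisfy \textup{(i)}. Let $\Omega'$ be any pseudoconvex domain, bounded or not, with $\Omega'\cap U=\Omega\cap U$. Then $(\Omega',U)$ is admissible, it satisfies \textup{(i)--(iv)}, and
\[
K_\Omega-K_{\Omega'}\in C^\infty\big((U\cap\ov\Omega)\times(U\cap\ov\Omega)\big).
\]
\end{theorem}

Thus localization holds at every boundary germ that lies on some bounded pseudoconvex domain whose $\db$-Neumann problem is hypoelliptic there. This includes points of infinite type with a superlogarithmic estimate.

The paper is organized as follows. In Section~\ref{sec:loc} we prove that (i) and (iv) are equivalent. The main point is that $L^2$ estimates save a fixed fraction of the trivial growth exponent of every derivative of the kernel, and that such a saving already implies smoothness. In Section~\ref{sec:P} we build plurisubharmonic functions from high derivatives of the kernel and prove Theorem~\ref{thm:P}. This gives regularity at the diagonal on a small subdomain, which we transfer to $\Omega$ in Section~\ref{sec:proofs}. Section~\ref{sec:two} treats condition (v).

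\section{Localization of Bergman kernels at points of arbitrary type}\label{sec:loc}

Put $\delta(z)=\min\{1,\operatorname{dist}(z,\p\Omega)\}$. When a point $p$ is fixed, we write $B_r=B(p,r)$. The $L^2$ norm and inner product over $E$ are $\|\cdot\|_E$ and $(\cdot,\cdot)_E$. Constants $C$ may depend on multi-indices and may change from line to line. Neighborhoods never depend on multi-indices.

\subsection{Boundary regularity from the growth of derivatives}

The first lemma is a form of the classical Hardy--Littlewood argument.

\begin{lemma}\label{lem:HL}
Let $p$ be a smooth boundary point of $\Omega$, and let $h$ be a smooth Hilbert space valued function on $\Omega\cap B_r$. Suppose there are $0\le\theta<1$ and $N\ge0$ such that
\[
\|D^\alpha h(z)\|\le C_\alpha\,\delta(z)^{-\theta|\alpha|-N}\qquad\text{for all }\alpha .
\]
Then every derivative of $h$ is bounded on $\Omega\cap B_{r'}$, where $r'>0$ depends only on $\Omega$, $p$ and $r$. Each bound is a fixed linear combination of finitely many $C_\alpha$.
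\end{lemma}

\begin{proof}
Let $\nu$ be the inner unit normal at $p$. Choose $r',t_0>0$ such that $z+t\nu\in\Omega\cap B_r$ and $\delta(z+t\nu)\ge t/2$ for $z\in\Omega\cap B_{r'}$ and $0<t\le t_0$. Set $g(t)=D^\alpha h(z+t\nu)$. Taylor's formula gives
\[
g(0)=\sum_{j<k}\frac{(-t_0)^j}{j!}g^{(j)}(t_0)+\frac{(-1)^k}{(k-1)!}\int_0^{t_0}t^{k-1}g^{(k)}(t)\,dt .
\]
The integrand is $O(t^{(1-\theta)k-\theta|\alpha|-N-1})$, uniformly in $z$. This is integrable when $k$ is large.
\end{proof}

A function whose derivatives are all bounded near a smooth boundary point is smooth up to the boundary there. The same holds on a product of two such neighborhoods.

\begin{lemma}\label{lem:sep}
Let $(\Omega,U)$ be admissible. Suppose that for all $p\in\p\Omega\cap U$ and $q\in\ov\Omega\cap U$ with $q\ne p$ there is $r>0$ such that, for all $\alpha$,
\begin{equation}\label{eq:sep}
|\p_z^\alpha K_\Omega(z,w)|\le C_\alpha\,\delta(w)^{-n-1},\qquad z\in\Omega\cap B(p,r),\ w\in\Omega\cap B(q,r).
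\end{equation}
Then \textup{(i)} holds.
\end{lemma}

\begin{proof}
If $q\in\Omega$, Cauchy's estimates in $w$ bound all derivatives of $K_\Omega$ near $(p,q)$, and Hermitian symmetry takes care of $(q,p)$.

Let $q\in\p\Omega$. Apply \eqref{eq:sep} to both $(p,q)$ and $(q,p)$. After shrinking $r$, Cauchy's estimates and Hermitian symmetry give
\begin{align*}
|\p_z^\alpha\p_{\ov w}^\beta K_\Omega(z,w)|
&\le C\min\{\delta(w)^{-n-1-|\beta|},\ \delta(z)^{-n-1-|\alpha|}\}\\
&\le C\,\delta(z)^{-(n+1+|\alpha|)/2}\,\delta(w)^{-(n+1+|\beta|)/2}.
\end{align*}
Now use Lemma~\ref{lem:HL} with $\theta=1/2$, first in $z$ and then in $w$.
\end{proof}

\subsection{$L^2$ estimates and approximation}

We use H\"ormander's theorem \cite{Ho65} in the following form; see \cite{GHH17} and \cite[\S2.3]{HHL26}.

\begin{theorem}\label{thm:H}
Let $\psi$ be plurisubharmonic on a pseudoconvex domain $\Omega$, and let $\psi-|z|^2$ be plurisubharmonic on $\Omega\cap W$, where $W$ is open. If $f$ is a $\db$-closed $(0,1)$-form in $L^2(\Omega,e^{-\psi})$ supported in $\Omega\cap W$, then there is $v$ with $\db v=f$ and
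\[
\int_\Omega|v|^2e^{-\psi}\le C\int_\Omega|f|^2e^{-\psi},
\]
where $C$ is an absolute constant.
\end{theorem}

Let $(\Omega,U)$ be admissible and $p\in\p\Omega\cap U$. Take $r$ so small that $\ov{B_{2r}}\subset U$, that $D=\Omega\cap B_r$ is connected, and that the function $\varphi-|z|^2$ from (B) is plurisubharmonic on $\Omega\cap B_{2r}$. Fix $\chi\in C_0^\infty(B_r)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{r/2}$. Theorem~\ref{thm:H} with $\psi=\varphi$ shows that for each $g\in A^2(D)$ there is $v\in L^2(\Omega)$ with
\begin{equation}\label{eq:solve}
\db v=g\,\db\chi,\qquad \|v\|_\Omega\le C\|g\|_{D\sm B_{r/2}} .
\end{equation}
We also need a quantitative approximation statement.

\begin{lemma}\label{lem:Runge}
There are $\varepsilon\in(0,r/2)$ and $A,C>0$ with the following property. For every $g\in A^2(D)$ with $\|g\|_D\le1$ and every $t\ge0$, there is $F\in A^2(\Omega)$ such that
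\[
\|F-g\|_{\Omega\cap B_\varepsilon}\le Ce^{-t},\qquad \|F\|_\Omega\le Ce^{At}.
\]
\end{lemma}

\begin{proof}
For $0<\varepsilon<r/2$ put $\psi=M\varphi+\chi\log(|z-p|^2+\varepsilon^2)$. The second term is plurisubharmonic on $B_{r/2}$, and outside $B_{r/2}$ it is bounded in $C^2$ uniformly in $\varepsilon$. We can therefore fix $M$, independent of $\varepsilon$, such that $\psi$ is plurisubharmonic on $\Omega$ and $\psi-|z|^2$ is plurisubharmonic on $\Omega\cap B_{2r}$.

There is $M_1$, independent of $\varepsilon$, with $\psi\ge-M_1$ on $\Omega\sm B_{r/2}$. On $\Omega\cap B_\varepsilon$ we have $\psi\le M\sup\varphi+\log(2\varepsilon^2)$. Fix $\varepsilon$ so that this is at most $-M_1-2$.

Let $\tau=t+1$. Theorem~\ref{thm:H} with the weight $\tau\psi$ gives $v$ with $\db v=g\,\db\chi$ and $\int_\Omega|v|^2e^{-\tau\psi}\le Ce^{\tau M_1}$. Hence
\[
\|v\|^2_{\Omega\cap B_\varepsilon}\le Ce^{-2\tau},\qquad \|v\|_\Omega^2\le Ce^{\tau(M_1+\sup\psi)}.
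\]
Take $F=\chi g-v$.
\end{proof}

\subsection{The localization theorem}

For a domain $G$, put $k^\alpha_{G,z}=\p_{\ov z}^\alpha K_G(\cdot,z)$. Thus $(F,k^\alpha_{G,z})_G=\p^\alpha F(z)$ for $F\in A^2(G)$. If $F$ is holomorphic on $B(z,\delta(z))$, then
\begin{equation}\label{eq:Cauchy}
|\p^\alpha F(z)|\le C\delta(z)^{-|\alpha|-n}\|F\|_{B(z,\delta(z))}.
\end{equation}
In particular, $\|k^\alpha_{\Omega,z}\|_\Omega\le C\delta(z)^{-|\alpha|-n}$.

For a subdomain $G\subset\Omega$ and $z\in G$, extend $k^\alpha_{G,z}$ by zero to $\Omega$. Its projection onto $A^2(\Omega)$ is $k^\alpha_{\Omega,z}$. Define
\begin{equation}\label{eq:e}
e^\alpha_z(G,\Omega)=k^\alpha_{G,z}-k^\alpha_{\Omega,z}=(I-P_\Omega)k^\alpha_{G,z}\in L^2(\Omega).
\end{equation}
The map $z\mapsto e_z^0$ is antiholomorphic, its derivatives are the $e^\alpha_z$, and
\[
K_G(w,z)-K_\Omega(w,z)=(e^0_z,e^0_w)_\Omega .
\]
Differentiating this identity, we see that if $G$ and $\Omega$ coincide near a smooth boundary point $p$, then
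\begin{equation}\label{eq:crit}
\begin{gathered}
K_G-K_\Omega\text{ is smooth near }(p,p)\text{ if and only if}\\
\|e_z^\alpha(G,\Omega)\|_\Omega\text{ is bounded near }p\text{ for every }\alpha .
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:down}
Let $(\Omega,U)$ be admissible and satisfy \textup{(i)}. Let $p\in\p\Omega\cap U$, and let $D=\Omega\cap B_r$ with $r$ as above. Then, for $z\in\Omega$ near $p$ and all $\alpha$,
\begin{equation}\label{eq:far}
\|k^\alpha_{\Omega,z}\|_{\Omega\sm B_r}\le\|e^\alpha_z(D,\Omega)\|_\Omega\le C_\alpha .
\end{equation}
\end{proposition}

\begin{proof}
The first inequality is clear from \eqref{eq:e}. Take $\varepsilon$ and $A$ from Lemma~\ref{lem:Runge}, and let $z\in\Omega\cap B_{\varepsilon/2}$. Then $B(z,\delta(z))\subset\Omega\cap B_\varepsilon$. Write $k=k^\alpha_{\Omega,z}$, $\delta=\delta(z)$ and $m=|\alpha|+n$. By (i),
\begin{equation}\label{eq:shell}
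\|k\|_{D\sm B_\varepsilon}\le C .
\end{equation}

\emph{Step 1. The estimate outside $D$.} By \eqref{eq:solve} and \eqref{eq:shell}, there is $v$ with $\db v=k\,\db\chi$ and $\|v\|_\Omega\le C$. The function $(1-\chi)k+v$ belongs to $A^2(\Omega)$ and equals $v$ on $\Omega\cap B_{r/2}$. Pairing it with $k$ gives
\[
\int_\Omega(1-\chi)|k|^2=\p^\alpha v(z)-(v,k)_\Omega .
\]
By \eqref{eq:Cauchy}, both terms on the right are $O(\delta^{-m})$. Together with \eqref{eq:shell}, this yields
\begin{equation}\label{eq:half}
\|k\|_{\Omega\sm B_\varepsilon}\le C\delta^{-m/2}.
\end{equation}

\emph{Step 2. The estimate on $D$.} The restriction $h$ of $e^\alpha_z(D,\Omega)$ to $D$ lies in $A^2(D)$. Let $g\in A^2(D)$ with $\|g\|_D\le1$, extended by zero to $\Omega$. Let $F$ be given by Lemma~\ref{lem:Runge}. Since $\p^\alpha F(z)=(F,k)_\Omega$, we have
\[
(g,h)_D=\p^\alpha g(z)-(g,k)_\Omega=\p^\alpha(g-F)(z)-(g-F,k)_\Omega .
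\]
Split the last integral over $\Omega\cap B_\varepsilon$ and its complement. Then \eqref{eq:Cauchy} and \eqref{eq:half} give
\[
|(g,h)_D|\le Ce^{-t}\delta^{-m}+Ce^{At}\delta^{-m/2}.
\]
Choose $t=\frac{m}{2A+2}\log\frac1\delta$ and take the supremum over $g$. We obtain
\[
\|h\|_D\le C\delta^{-\theta m},\qquad \theta=1-\frac1{2A+2}.
\]

\emph{Step 3. Conclusion.} The number $\theta\in(1/2,1)$ does not depend on $\alpha$. Steps 1 and 2 show that
\[
\|e^\alpha_z(D,\Omega)\|_\Omega\le C_\alpha\,\delta(z)^{-\theta(|\alpha|+n)}\qquad\text{for all }\alpha .
\]
Lemma~\ref{lem:HL}, applied to $z\mapsto e^0_z(D,\Omega)$, proves \eqref{eq:far}.
\end{proof}

We now pass from $D$ to another domain with the same germ. As in \cite[\S2.4]{HHL26}, we cut off the kernel of the small domain and correct it by H\"ormander's estimate on the large one.

\begin{proposition}\label{prop:up}
Let $(\Omega,U)$ be admissible and satisfy \textup{(i)}, and let $p\in\p\Omega\cap U$. Let $\Omega'$ be a pseudoconvex domain that coincides with $\Omega$ near $p$ and satisfies \textup{(B)} at $p$. Then $K_\Omega-K_{\Omega'}$ is smooth near $(p,p)$.
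\end{proposition}

\begin{proof}
Choose $r$ so small that $\Omega\cap B_{2r}=\Omega'\cap B_{2r}$ and \eqref{eq:solve} holds on both domains. Let $g=k^\alpha_{D,z}$. Applying \eqref{eq:far} with the radii $r$ and $r/2$, we get, for $z$ near $p$,
\[
\|g\|_{D\sm B_{r/2}}\le\|e^\alpha_z(D,\Omega)\|_\Omega+\|k^\alpha_{\Omega,z}\|_{\Omega\sm B_{r/2}}\le C .
\]
Solve $\db v=g\,\db\chi$ on $\Omega'$ with $\|v\|_{\Omega'}\le C$. Since $\chi g-v\in A^2(\Omega')$,
\[
\|e^\alpha_z(D,\Omega')\|_{\Omega'}=\|(I-P_{\Omega'})((1-\chi)g+v)\|_{\Omega'}\le C .
\]
By \eqref{eq:crit}, both $K_D-K_{\Omega'}$ and $K_D-K_\Omega$ are smooth near $(p,p)$.
\end{proof}

\begin{corollary}\label{cor:equiv}
For an admissible pair $(\Omega,U)$, conditions \textup{(i)} and \textup{(iv)} are equivalent. If they hold, they also hold for every admissible pair $(\Omega',U')$ with $U'\subset U$ and $\Omega'\cap U'=\Omega\cap U'$.
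\end{corollary}

\begin{proof}
Proposition~\ref{prop:up} shows that (i) implies (iv). Assume (iv), and let $p\ne q$ be as in Lemma~\ref{lem:sep}. Take $G=\Omega\cap B(p,r)$ with $r<|p-q|/3$ small. By \eqref{eq:crit}, $\|k^\alpha_{\Omega,z}\|_{\Omega\sm B(p,r)}$ is bounded for $z$ near $p$. The mean value inequality in $w$ now gives \eqref{eq:sep}, and hence (i).

For the last assertion, write $K_G-K_{\Omega'}=(K_G-K_\Omega)+(K_\Omega-K_{\Omega'})$. By Proposition~\ref{prop:up}, $(\Omega',U')$ satisfies (iv).
\end{proof}

\section{Property (P) and regularity on subdomains}\label{sec:P}

Let $X\subset\CC^n$ be compact. A \emph{Jensen measure} for $q\in X$ is a probability measure $\mu$ on $X$ such that $v(q)\le\int v\,d\mu$ for every continuous plurisubharmonic function $v$ near $X$. We use the following results of Sibony \cite{Si87}.
\begin{itemize}
\item[(S1)] $X$ has Property (P) if and only if, for every $q\in X$, the point mass at $q$ is the only Jensen measure for $q$.
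\item[(S2)] A compact set that is a countable union of compact sets with Property (P) has Property (P). Compact subsets of a strongly pseudoconvex hypersurface have Property (P).
\item[(S3)] If $G$ is a smoothly bounded pseudoconvex domain and $\p G$ has Property (P), then every continuous real function on $\p G$ extends to a continuous function on $\ov G$ that is plurisubharmonic in $G$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:P}}

Fix $p\in\p\Omega\cap U$. By (S2), it suffices to treat $X=\p\Omega\cap\ov{B_r}$ for some small $r$. By Corollary~\ref{cor:equiv}, we may replace $\Omega$ and $U$ by their intersections with a small ball about $p$. So we assume that $\Omega$ is bounded.

Let $\nu$ be the inner unit normal at $p$. Choose $r$ so that $\ov{B_{3r}}\subset U$ and, for $x\in X$ and all small $\varepsilon>0$,
\[
x+\varepsilon\nu\in\Omega,\qquad \delta(x+\varepsilon\nu)\ge\varepsilon/2,\qquad \operatorname{dist}(x-\varepsilon\nu,\Omega)\ge\varepsilon/2 .
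\]
Let $q\in X$ and let $\mu$ be a Jensen measure for $q$. Fix $0<\eta<r$ and an integer $k\ge1$. With $\p_\nu=\sum\nu_j\,\p/\p z_j$, put
\[
u(z)=\log\Big(1+\int_{\Omega\cap B(q,\eta)}|\p_\nu^kK_\Omega(z,w)|^2\,dV(w)\Big).
\]
This is the logarithm of the squared norm of a nonvanishing holomorphic map into a Hilbert space. It is therefore continuous and plurisubharmonic on $\Omega$. Hence $v_\varepsilon(x)=u(x+\varepsilon\nu)$ is continuous and plurisubharmonic near $X$. We claim that, with $C$ independent of $\varepsilon$,
\begin{align}
v_\varepsilon&\le2(k+n)\log(1/\varepsilon)+C&&\text{on }X,\label{eq:a}\\
v_\varepsilon&\le C&&\text{on }X\sm B(q,2\eta),\label{eq:b}\\
v_\varepsilon(q)&\ge2(k+1)\log(1/\varepsilon)-C.\label{eq:c}
\end{align}

Inequality \eqref{eq:a} follows from \eqref{eq:Cauchy}, and \eqref{eq:b} follows from (i). To prove \eqref{eq:c}, consider the function $g(\zeta)=\varepsilon(\zeta+\varepsilon)^{-2}$ on the slice $\{\zeta\in\CC:q+\zeta\nu\in\Omega\}$. There $|\zeta+\varepsilon|\ge\varepsilon/2$, so the integral of $|g|^2$ over the slice is at most $4\pi$. The Ohsawa--Takegoshi theorem \cite{OT87} extends $g$ to $F\in A^2(\Omega)$ with $\|F\|_\Omega\le C$. At $z=q+\varepsilon\nu$ we have
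\[
|\p_\nu^kF(z)|=|g^{(k)}(\varepsilon)|=(k+1)!\,2^{-k-2}\varepsilon^{-k-1}.
\]
Hence $\|\p_\nu^kK_\Omega(z,\cdot)\|_\Omega\ge c\,\varepsilon^{-k-1}$ for some $c>0$. By \eqref{eq:far} at the point $q$, the norm over $\Omega\sm B(q,\eta)$ stays bounded as $\varepsilon\to0$. This proves \eqref{eq:c}.

Insert \eqref{eq:a}--\eqref{eq:c} into $v_\varepsilon(q)\le\int v_\varepsilon\,d\mu$, divide by $2\log(1/\varepsilon)$, and let $\varepsilon\to0$. The result is
\[
k+1\le(k+n)\,\mu\big(X\cap B(q,2\eta)\big).
\]
Letting $k\to\infty$ and then $\eta\to0$, we find that $\mu$ is the point mass at $q$. The theorem follows from (S1). \qed

\subsection{A regular subdomain}

The construction in the next lemma goes back to Amar \cite{Am84} and Bell \cite{Be86}. We recall it because we need to know the weakly pseudoconvex points of the subdomain.

\begin{lemma}\label{lem:G}
Let $(\Omega,U)$ be admissible and satisfy \textup{(i)}, and let $p\in\p\Omega\cap U$. For every small $r>0$ there is a smoothly bounded pseudoconvex domain $G\subset\Omega\cap B_{2r}$ such that $G\cap B_r=\Omega\cap B_r$ and $\p G$ has Property \textup{(P)}. The $\db$-Neumann operators of $G$ are bounded on $W^s(G)$ for all $s\ge0$.
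\end{lemma}

\begin{proof}
Assume $p=0$, and let $\rho$ be a smooth defining function of $\Omega$ near $0$. By pseudoconvexity, its complex Hessian satisfies
\[
L_\rho(z;\xi)\ge-C\big(|\rho(z)||\xi|^2+|\xi||\p\rho(z)\xi|\big)
\]
near $0$. Let $\kappa(s)$ be smooth and convex, zero for $s\le r^2$ and positive for $s>r^2$. Put $\sigma=\rho+a\kappa(|z|^2)$. We take $a$ so large that $\sigma>0$ on $\p B_{2r}$. By Sard's theorem, we may also take $a$ to be a regular value of $-\rho/\kappa(|z|^2)$ on $\{r<|z|<2r\}$. The component $G$ of $\{z\in B_{2r}:\sigma<0\}$ that contains $\Omega\cap B_r$ is then smoothly bounded.

Let $z\in\p G$ with $|z|>r$, and let $\xi\ne0$ satisfy $\p\sigma(z)\xi=0$. Convexity gives $|\rho|=a\kappa\le3r^2a\kappa'$, and we have $|\p\rho(z)\xi|\le2ra\kappa'|\xi|$. Thus, for small $r$,
\[
L_\sigma(z;\xi)\ge a\kappa'(1-3Cr^2-2Cr)|\xi|^2>0 .
\]
So $G$ is pseudoconvex, and $\p G$ is strongly pseudoconvex outside $\p\Omega\cap\ov{B_r}$. By Theorem~\ref{thm:P} and (S2), $\p G$ has Property (P). This implies that the $\db$-Neumann operators are compact \cite{Ca84}, and compactness implies boundedness on every $W^s(G)$ \cite{KN65}; see also \cite[Chapter 4]{St10}.
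\end{proof}

\section{Proof of Theorem \ref{thm:main}, Corollary \ref{cor:compact} and Theorem \ref{thm:local}}\label{sec:proofs}

\begin{proof}[Proof of the equivalence of \textup{(i)--(iv)} in Theorem \ref{thm:main}]
We know from Corollary~\ref{cor:equiv} that (i) and (iv) are equivalent.

\emph{Step 1. Condition \textup{(i)} implies \textup{(ii)} and \textup{(iii)}.} Let $u\in L^2(\Omega)$ be orthogonal to $A^2(\Omega)$, and suppose that the distribution $\db u$ is smooth on $V\cap\ov\Omega$. We show that $u$ is smooth on $V\cap\ov\Omega$. This gives (iii), and it gives (ii) on taking $u=f-P_\Omega f$.

Interior smoothness follows from ellipticity. Let $p\in V\cap\p\Omega$, and take $G$ from Lemma~\ref{lem:G} with $\ov G\subset V$. On $G$, the function $u-P_Gu$ is the canonical solution for the smooth form $\db u$. Hence $u-P_Gu\in C^\infty(\ov G)$. Since $u$ is orthogonal to $k^\alpha_{\Omega,z}$,
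\[
\p^\alpha(P_Gu)(z)=(u,k^\alpha_{G,z})_G=(u,e^\alpha_z(G,\Omega))_\Omega .
\]
By (iv) and \eqref{eq:crit}, this is bounded near $p$ for every $\alpha$. So $P_Gu$ is smooth up to the boundary near $p$, and so is $u$.

\emph{Step 2. Each of \textup{(ii)} and \textup{(iii)} implies \textup{(i)}.} We use Kerzman's test functions \cite{Ke72}. Let $p\ne q$ be as in Lemma~\ref{lem:sep}. Choose $r$ so that $V=B(p,2r)$ lies in $U$ and is disjoint from $B(q,2r)$. For $w\in\Omega\cap B(q,r)$, let $\phi_w$ be a standard radial mollifier centered at $w$, of radius $\frac12\min\{\delta(w),r\}$. Then $\phi_w=0$ on $V$, $P_\Omega\phi_w=K_\Omega(\cdot,w)$, and
\[
\|\phi_w\|_\Omega+\|\db\phi_w\|_\Omega\le C\delta(w)^{-n-1}.
\]

Under (ii), the closed graph theorem gives
\[
\sup_{\Omega\cap B(p,r)}|\p^\alpha P_\Omega f|\le C\|f\|_\Omega
\]
for all $f\in L^2(\Omega)$ that vanish on $V\cap\Omega$. Take $f=\phi_w$. Under (iii), it gives
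\[
\sup_{\Omega\cap B(p,r)}|\p^\alpha u|\le C(\|u\|_\Omega+\|\db u\|_\Omega)
\]
for all $u\perp A^2(\Omega)$ such that $\db u$ is square integrable and vanishes on $V\cap\Omega$. Take $u=\phi_w-K_\Omega(\cdot,w)$. In both cases we obtain \eqref{eq:sep}, and Lemma~\ref{lem:sep} gives (i).
\end{proof}

Condition (v) is treated in Section~\ref{sec:two}.

\begin{proof}[Proof of Corollary \ref{cor:compact}]
If $N_1$ is hypoelliptic, then (iii) holds with $U=\CC^n$. So (i) holds under either hypothesis, and $\p\Omega$ has Property (P) by Theorem~\ref{thm:P}. Compactness and Sobolev regularity of $N_q$ follow from \cite{Ca84,KN65}. Sobolev regularity of $N_1$ implies that of $P_\Omega$ by \cite{BS90}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We first verify (B) for $\Omega'$ at a point $p\in\p\Omega\cap U$. Take $G$ and $r$ from Lemma~\ref{lem:G}, with $\ov{B_{2r}}\subset U$. By (S3), the function $-|z-p|^2$ on $\p G$ extends to $v\in C(\ov G)$, plurisubharmonic in $G$. The maximum principle gives $v<0$ on $\ov G\sm\{p\}$. Hence $v\le-2c$ on $\ov G\sm B_{r/2}$ for some $c>0$. Define
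\[
\varphi=\max\{v+cr^{-2}|z-p|^2,\,-c\}\ \text{ on }\Omega'\cap B_r,\qquad \varphi=-c\ \text{ on }\Omega'\sm B_r .
\]
Then $\varphi$ is bounded and plurisubharmonic on $\Omega'$, and it equals $v+cr^{-2}|z-p|^2$ near $p$. So $r^2\varphi/c$ satisfies (B), and $(\Omega',U)$ is admissible.

By Corollary~\ref{cor:equiv}, $(\Omega',U)$ satisfies (i), and hence (ii)--(iv). Off the boundary diagonal, both kernels are smooth. At points of the boundary diagonal, their difference is smooth by Proposition~\ref{prop:up}.
\end{proof}

\section{The $\db$-Neumann problem in dimension two}\label{sec:two}

Let $\Omega\subset\CC^2$ be bounded. We have seen that (v) implies (iii). To finish the proof of Theorem~\ref{thm:main}, we assume (i)--(iv) and prove (v).

We use the ellipticity of the problem in top degree. Let $W\subset\CC^2$ be a bounded pseudoconvex domain whose boundary is smooth in an open set $V$. Then:
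\begin{itemize}
\item[(E)] if a $(0,2)$-form $g\in\operatorname{Dom}\db^*$ on $W$ is such that the distribution $\db\,\db^*g$ is smooth on $V\cap\ov W$, then $g$ is smooth on $V\cap\ov W$.
\end{itemize}
Indeed, extend the coefficient of $g$ by zero. Its derivatives $\p/\p z_j$ lie in $L^2(\CC^2)$, so it belongs to $W^1(\CC^2)$ by Plancherel's theorem. On $(0,2)$-forms, $\db\,\db^*$ is a constant multiple of the Laplacian. Thus (E) is boundary regularity for the Dirichlet problem.

\begin{lemma}\label{lem:first}
Let $W\subset\CC^2$ be bounded, and let $(W,V)$ be admissible and satisfy \textup{(iii)}. If $\alpha\in L^2_{(0,1)}(W)$ is smooth on $V\cap\ov W$, then so are $\db N_1\alpha$ and $\db^*N_1\alpha$.
\end{lemma}

\begin{proof}
Put $f=\db^*N_1\alpha$ and $g=\db N_1\alpha$, so that $\alpha=\db f+\db^*g$. Then $\db\,\db^*g=\db\alpha$, and $g$ is smooth on $V\cap\ov W$ by (E). Hence $\db f$ is smooth there. Since $f\perp A^2(W)$, (iii) applies to $f$.
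\end{proof}

Let $\alpha\in L^2_{(0,1)}(\Omega)$ be smooth on $V\cap\ov\Omega$, with $V\subset U$ open, and put $\beta=N_1\alpha$. By Lemma~\ref{lem:first}, $\db\beta$ and $\db^*\beta$ are smooth on $V\cap\ov\Omega$. The form $\beta$ is smooth in $V\cap\Omega$ by interior ellipticity.

Fix $p\in V\cap\p\Omega$, and take $G$ and $r$ from Lemma~\ref{lem:G} with $\ov{B_{2r}}\subset V$. By Corollary~\ref{cor:equiv}, $(G,B_r)$ satisfies (i), and hence (iii). From now on, $N_q$ denotes the $\db$-Neumann operators of $G$. Put $S=\db^*N_1:L^2_{(0,1)}(G)\to L^2(G)$. Its adjoint $S^*$ agrees with $N_1\db$ on $\operatorname{Dom}\db$. Therefore $S^*$ maps $W^{s+1}$ boundedly to $W^s$ for all $s\ge0$.

Let $\chi\in C_0^\infty(B_r)$ equal $1$ on $B_{r/2}$. Since $G$ and $\Omega$ coincide in $B_r$, the form $\gamma=\chi\beta$ lies in $\operatorname{Dom}\db\cap\operatorname{Dom}\db^*$ on $G$. The Hodge decomposition gives
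\begin{equation}\label{eq:Hodge}
\gamma=S^*(\db^*\gamma)+\db^*N_2(\db\gamma).
\end{equation}
The form $\db\gamma$ is smooth on $B_{r/2}\cap\ov G$. By (E), so is the last term of \eqref{eq:Hodge}.

Next, $\db^*\gamma=\chi\,\db^*\beta+b$, where $b\in L^2(G)$ is supported in $\operatorname{supp}d\chi$. The form $S^*(\chi\,\db^*\beta)$ is smooth on $\ov G$. It remains to show that $S^*b$ is smooth near $p$. Choose $\chi_1\in C_0^\infty(B_{r/4})$ equal to $1$ near $p$, and $\chi_2\in C_0^\infty(B_r\sm\ov{B_{r/3}})$ equal to $1$ on $\operatorname{supp}d\chi$. It suffices to prove that
\[
T=\chi_1S^*\chi_2
\]
maps $L^2$ into $W^s$ for every $s$.

Fix an integer $s\ge1$. We know that $T:W^{2s+1}\to W^{2s}$ is bounded. Apply Lemma~\ref{lem:first} on $G$ with the open set $B_r\sm\ov{B_{r/4}}$. It shows that $T^*=\chi_2S\chi_1$ maps $L^2$ into $C^\infty(\ov G)$. By the closed graph theorem, $T^*:L^2\to W^{2s+1}$ is bounded.

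Let $\Lambda_0,\Lambda_1\ge I$ be self-adjoint operators on $L^2_{(0,1)}(G)$ and $L^2(G)$, with domains $W^{2s}$ and $W^{2s+1}$ respectively. Then $\Lambda_0T\Lambda_1^{-1}$ is bounded, and $T\Lambda_1$ extends to the bounded operator $(\Lambda_1T^*)^*$. For $f$ and $\eta$ with bounded spectral support with respect to $\Lambda_1$ and $\Lambda_0$, consider
\[
\zeta\longmapsto\big(T\Lambda_1^{1-2\zeta}f,\ \Lambda_0^{\ov\zeta}\eta\big)_G,\qquad0\le\operatorname{Re}\zeta\le1 .
\]
This function is bounded and holomorphic, and on both edges of the strip its modulus is at most $C\|f\|_G\|\eta\|_G$. The three lines theorem at $\zeta=1/2$ gives
\[
|(Tf,\Lambda_0^{1/2}\eta)_G|\le C\|f\|_G\|\eta\|_G .
\]
Thus $T$ maps $L^2$ into $\operatorname{Dom}\Lambda_0^{1/2}=[L^2,W^{2s}]_{1/2}=W^s$; see \cite[Chapter 1]{LM72}. Hence $\beta$ is smooth up to the boundary near $p$. This proves (v) and completes the proof of Theorem~\ref{thm:main}. \qed

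\end{document}
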